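\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\ord}{ord}
\newcommand{\ba}{\bar\alpha}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fj}{\mathfrak{j}}

\begin{document}
\title{Moufang sets with abelian root groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every quadratic Jordan division algebra gives rise to a Moufang set with abelian root groups.
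We prove the conjecture that every proper Moufang set with abelian root groups arises in this way.
There is no restriction on the characteristic, and no finiteness or continuity assumption.
The main point is that the Hua maps depend quadratically on their parameter.
We show that a failure of this property produces a valuation on an ultrapower of the Moufang set, and that the existence of a valuation forces the Hua maps to be quadratic.
\end{abstract}

\paragraph{2020 Mathematics Subject classification:} 20E42, 17C30, 17C60, 20B22

\paragraph{Keywords} Moufang sets, rank one groups, quadratic Jordan algebras, valuations

\section*{Introduction}

Jordan pairs and their generalizations serve as coordinates for groups generated by two opposite unipotent subgroups. Loos \cite{Loos95} attached a projective elementary group to each Jordan pair. Barbier, De Medts and Smet \cite{BDMS23} extended this to operator Kantor pairs over arbitrary rings, where the unipotent subgroups are nilpotent of class at most two. Both constructions start from operators that are \emph{assumed} to be homogeneous polynomial maps. The converse problem asks whether an abstract group already determines such operators. The abstract groups of rank one are described by the Moufang sets of Tits \cite{Tits92}.

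De Medts and Weiss \cite{DW06} associated a Moufang set $\mathbb{M}(J)$ with abelian root groups to each quadratic Jordan division algebra $J$, and Boelaert, De Medts and Stavrova \cite{BDS19} extended this to structurable division algebras. It is a central conjecture in the subject that the $\mathbb{M}(J)$ exhaust the proper Moufang sets with abelian root groups; see \cite[\S 7.6]{DS09} and \cite{Gru16}. Segev \cite{Seg09} proved that these Moufang sets are special. De Medts and Segev \cite{DS08} reduced the conjecture to linearity properties of the Hua maps, at least in characteristic different from $2$ and $3$. The conjecture is known for finite Moufang sets (see \cite{DS09}), for abelian Hua groups \cite{DW06,Gru10}, and for closed root groups acting on the boundary of a locally finite tree \cite{CDM13,CG14}. More recently, Gr\"uninger \cite{Gru24} proved it under a finite-dimensionality hypothesis, assuming an infinite centroid.

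We prove the conjecture in general.

\begin{maintheorem}
Every proper Moufang set with abelian root groups is isomorphic to $\mathbb{M}(J)$ for some quadratic Jordan division algebra $J$.
\end{maintheorem}

Quadratic Jordan division algebras were classified by McCrimmon and Zel'manov \cite{McZ88}, so this completes the classification of proper Moufang sets with abelian root groups. In terms of permutation groups, suppose that a point stabilizer of a doubly transitive group has an abelian normal subgroup which is regular on the remaining points. Then the conjugates of this subgroup generate either a sharply $2$-transitive group or the little projective group of some $\mathbb{M}(J)$. In terms of \cite[\S 5.1]{BDMS23}, a proper Moufang set with abelian root groups is always coordinatized by an operator Kantor pair: the homogeneity of the operators comes for free.

\paragraph{Outline.}

In Section \ref{se:special}, we collect the identities that we need and reduce the Main Theorem to the statement that the Hua maps $Q_x$ are quadratic in $x$.

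In Section \ref{se:covering}, we suppose that they are not, and study the iterated differences of the functions $x \mapsto Q_xb$. We show that arbitrarily long differences survive. Their annihilators then yield, in an ultrapower, two proper subspaces $V,W$ such that $x \in V$ or $x^{-1} \in W$ for all $x \neq 0$.

In Section \ref{se:valuation}, we improve such a pair so that exactly one of the two alternatives holds, as for a valuation ring and its maximal ideal.

In Section \ref{se:quadratic}, we show that the existence of an improved pair makes $Q$ quadratic. We do this by a first order expansion. As the Hua maps need not respect the valuation, the expansion is only valid at certain good elements, and we find enough of these with the Hales--Jewett theorem.

Ultrapowers and valuations were brought to this problem in \cite{Gru24}, where the valuation lives on the centroid. The inductive step in Proposition \ref{prop growth} is modelled on the modular representation theory of $\mathrm{GL}_2$ over local fields \cite{BL94}, and root elements indexed by the powers of one element also appear in \cite{CG14}. The passage from ideals of a group ring to valuations is in the spirit of \cite{Ber71}.

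\bigskip

Throughout the paper, maps act on the left and $U^\# = U \setminus \{0\}$. Ultrapowers are taken with respect to a non-principal ultrafilter on $\mathbb{N}$.

\section{Special Moufang sets}\label{se:special}

In this section, we fix our notation and explain why it is sufficient to prove that the Hua maps are quadratic.

\subsection{Definition and basic identities}

\begin{definition}
A \textit{Moufang set} is a set $X$ with $|X| \geq 3$, together with \textit{root groups} $U_x \leq \mathrm{Sym}(X)$ for $x \in X$, such that $U_x$ fixes $x$, is regular on $X \setminus \{x\}$, and permutes the root groups by conjugation. It is \textit{proper} if the \textit{little projective group} $\langle U_x \mid x \in X\rangle$ is not sharply $2$-transitive.
\end{definition}

A proper Moufang set with abelian root groups is special \cite{Seg09}. From now on, $\mathbb{M}$ is a special Moufang set with abelian root groups. We write $X = U \cup \{\infty\}$, so that $U_\infty$ consists of the translations $\alpha_a \colon x \mapsto x + a$ of the abelian group $U$, and we fix $1 \in U^\#$. We use the following standard facts; see \cite{DW06}, \cite[\S\S 4, 5]{DS08} and \cite[\S 7]{DS09}.
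\begin{itemize}
\item $U$ is a vector space over a prime field $\Phi$, say of characteristic $p \geq 0$.
\item There is an involution $j \colon x \mapsto x^{-1}$ of $X$ (the negative of the $\mu$-map of $1$) which swaps $0$ and $\infty$, permutes the root groups, and satisfies $(\lambda x)^{-1} = \lambda^{-1}x^{-1}$ for $\lambda \in \Phi^\times$. Thus $U_0$ consists of the maps $\ba_b = j\alpha_b j \colon x \mapsto x^b := (x^{-1} + b)^{-1}$.
\item For $x \in U^\#$, the map $\mu_x = \alpha_x \ba_{-x^{-1}} \alpha_x$ is an involution of the form $-Q_x j$, where the \textit{Hua map} $Q_x$ is an automorphism of $U$. We have
\[ Q_1 = \mathrm{Id}, \quad Q_{\lambda x} = \lambda^2 Q_x, \quad Q_x x^{-1} = x, \quad Q_{x^{-1}} = Q_x^{-1} = jQ_xj. \]
\end{itemize}
We set $Q_0 = 0$ and $Q_{x,y} = Q_{x+y} - Q_x - Q_y$. We call $Q$ \textit{quadratic} if $Q_{x,y}$ is biadditive.

Let $G = \langle j, U_\infty\rangle$. The stabilizer of $\infty$ in $G$ acts by affine maps on $U$, and the stabilizer $H$ of $0$ and $\infty$ acts linearly. For $h \in H$ we write $h^\vee = jhj$. Since $h\mu_xh^{-1} = \mu_{hx}$, we have $Q_{hx}h^\vee = hQ_x$, and in particular $Q_{Q_xy} = Q_xQ_yQ_x$. Powers are defined by $y^0 = 1$, $y^1 = y$ and $y^{n+2} = Q_yy^n$ for $n \in \mathbb{Z}$. They satisfy $(y^n)^{-1} = y^{-n}$ and $Q_{y^n} = Q_y^n$.

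Replacing $1$ by $e \in U^\#$ replaces $j$ by $Q_ej$ and $Q_x$ by $Q_xQ_e^{-1}$. We call this the \textit{$e$-isotope}. An ultrapower of $\mathbb{M}$ is again special with abelian root groups \cite[\S 2]{Gru24}. Whether $Q$ is quadratic is not affected by passing to an isotope or an ultrapower.

The next identities are known \cite{DS08}; we derive them in our notation. Set $\beta(x,b) = Q_xQ_{x^{-1}+b}$ for $x \neq 0$, and $\beta(0,b) = \mathrm{Id}$.

\begin{lemma}\label{lem identities}
For $x,y,b \in U^\#$ we have, with $x^b \neq \infty$ in \eqref{eq add},
\begin{gather}
(x+y)^{-1} = x^{-1} - Q_x^{-1}(y^{x^{-1}}), \qquad x^b = x - Q_x(b^x), \label{eq hua}\\
(x^{-1}+y^{-1})^{-1} = x - Q_x(x+y)^{-1}, \qquad x^{-1} = (x+y)^{-1} + (x + Q_xy^{-1})^{-1}, \label{eq hua2}\\
Q_{x+y} = Q_xQ_{x^{-1}+y^{-1}}Q_y = \beta(x,y^{-1})Q_y, \label{eq Qsum}\\
(x+y)^b = x^b + \beta(x,b)^{-1}(y^{b^x}), \label{eq add}\\
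Q_{x,y}\, y^{-1} = 2x, \label{eq star}\\
\alpha_x\ba_b\alpha_{-x} = \ba_{x^{-1}}\alpha_{-Q_xb}\ba_{-x^{-1}}. \label{eq conj}
\end{gather}
(The second formula in \eqref{eq hua2} requires $x + y \neq 0$.)
\begin{proof}
The definition of $\mu_{-x^{-1}}$ can be rewritten as
\begin{equation}\label{eq bruhat}
j\alpha_x = \alpha_{x^{-1}}(-Q_x^{-1})\ba_{x^{-1}}.
\end{equation}
Evaluating at $y$ gives \eqref{eq hua}, of which \eqref{eq hua2} is a reformulation. Apply \eqref{eq bruhat} twice to $\ba_b\alpha_x = j\alpha_bj\alpha_x$. We get $\alpha_{x^b}h^{-1}\ba_{b^x}$, with $h = Q_xQ_{x^{-1}+b}$ if we start from the right and $h = Q_{x+b^{-1}}Q_b$ if we start from the left. This proves \eqref{eq Qsum} and \eqref{eq add}. The symmetry of the first formula in \eqref{eq hua2} gives $(Q_a - Q_c)(a+c)^{-1} = a - c$, and $a = x+y$, $c = -x$ yields \eqref{eq star}. Finally, $\mu_x = j\mu_{-x^{-1}}j = \ba_{-x^{-1}}\alpha_x\ba_{-x^{-1}}$, and substituting the resulting expression for $\alpha_x$ gives \eqref{eq conj}.
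\end{proof}
\end{lemma}

By the symmetry of \eqref{eq Qsum}, we also have
\begin{equation}\label{eq commute}
Q_yQ_x^{-1}Q_{x+y} = Q_{x+y}Q_x^{-1}Q_y.
\end{equation}
In particular, $Q_{1+y}$ commutes with $Q_y$.

\subsection{Reduction to quadratic Hua maps}

The following is \cite[5.12]{DS08} if $p \neq 2,3$, and is due to Gr\"uninger in general; cf.\ \cite[\S 1]{Gru24}. We include a short proof.

\begin{proposition}\label{prop reduction}
If $Q$ is quadratic, then $J = (U,Q,1)$ is a quadratic Jordan division algebra and $\mathbb{M} \cong \mathbb{M}(J)$.
\begin{proof}
Fix $u \in U^\#$ and set $L(x,u) = Q_{x,u^{-1}}Q_u$. This is additive in $x$, and equals $Q_xQ_{x^{-1},u}$ for $x \neq 0$ by \eqref{eq Qsum}. Set $\eta(x) = L(x,u)1$, so that $\eta(1) = 2u$. For $y \neq 0,-1$, apply the additive map $x \mapsto Q_{1+y}Q_{x,u}1$ to the identity $(1+y)^{-1} + (1+y^{-1})^{-1} = 1$. We obtain $\eta(1+y) + Q_y\eta(1+y^{-1}) = 2Q_{1+y}u$, that is,
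\[ \eta(y) + Q_{y,u}1 = 2Q_{y,1}u. \]
On the other hand, $L(x,u)x = 2Q_xu$ by \eqref{eq star}, which linearizes to $\eta(y) + Q_{1,u}y = 2Q_{y,1}u$. Hence $Q_{y,u}1 = Q_{1,u}y$, and this is clear for $y = 0,-1$ as well.

In the $b^{-1}$-isotope, this reads $Q_{u,y}b = L(u,b)y$. So the operator $V_{u,b} \colon y \mapsto Q_{u,y}b$ equals $L(u,b)$, and $V_{u,b}Q_u = Q_uQ_{u^{-1},b}Q_u = Q_uV_{b,u}$. Together with $Q_1 = \mathrm{Id}$ and $Q_{Q_xy} = Q_xQ_yQ_x$, these are the axioms of a quadratic Jordan algebra. Since all $Q_x$ with $x \neq 0$ are invertible, they persist under scalar extension by the main theorem of \cite{Gru16}. As $j$ is the inversion of $J$, we have $\mathbb{M} \cong \mathbb{M}(J)$.
\end{proof}
\end{proposition}

\section{Covering pairs}\label{se:covering}

\begin{definition}
A \textit{covering pair} is a pair $(V,W)$ of proper subspaces of $U$ such that $x \in V$ or $x^{-1} \in W$ for each $x \in U^\#$. It is a \textit{valuation pair} if, in addition, the two alternatives never hold simultaneously.
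\end{definition}

If $(V,W)$ is such a pair, then so are $(W,V)$ and $(hV,h^\vee W)$ for $h \in H$, and $(V,Q_eW)$ is such a pair for the $e$-isotope. In this section, we construct a covering pair under the assumption that $Q$ is not quadratic.

\subsection{Vector fields}

Let $\cM$ be the space of all maps $\xi \colon X \to U$, which we call \textit{vector fields}. It is a $G$-module: for $a \in U$, $h \in H$ and $x \in U$ we have
\begin{align*}
(\alpha_a\xi)(x) &= \xi(x-a), & (\alpha_a\xi)(\infty) &= \xi(\infty),\\
(h\xi)(x) &= h\,\xi(h^{-1}x), & (h\xi)(\infty) &= h^\vee\xi(\infty),\\
(j\xi)(x) &= -Q_x\xi(x^{-1}) \ \ (x \neq 0), & (j\xi)(0) &= -\xi(\infty), \quad (j\xi)(\infty) = -\xi(0).
\end{align*}
Indeed, let $G_0 = U_0 \rtimes H$ act on $U$ through $H$, and consider the coinduced module of all $G_0$-equivariant maps $F \colon G \to U$. Setting $\xi(x) = F(\alpha_{-x})$ and $\xi(\infty) = -F(j)$ identifies it with $\cM$, and the formulas follow from \eqref{eq bruhat}.

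We identify $b \in U$ with the vector field which is $b$ on $U$ and $0$ at $\infty$, and we set $f_b = -jb$. So $f_b(x) = Q_xb$ for $x \in U$. Write $\Delta_a = \alpha_{-a} - 1$, an element of the commutative group ring $\Lambda = \Phi[U_\infty]$, and note that $\Delta_{a+c} = \Delta_a + \Delta_c + \Delta_a\Delta_c$. The map $Q$ is quadratic if and only if all $\Delta_u\Delta_v\Delta_wf_b$ vanish. Equation \eqref{eq star} says that
\begin{equation}\label{eq star2}
(\Delta_{b^{-1}}f_b)(x) = 2x + b^{-1} \qquad (x \in U).
\end{equation}
For $u,b \in U^\#$, let $D(u,b) = \Delta_uf_b - Q_ub$. This is the vector field $x \mapsto Q_{x,u}b$, and it vanishes at $0$ and $\infty$. We have
\[ hD(u,b) = D(hu,h^\vee b), \qquad jD(u,b) = -D(u^{-1},Q_ub), \qquad \Delta_{b^{-1}}D(u,b) = 2u. \]

\begin{lemma}\label{lem torus}
Let $u,b \in U^\#$, set $a = b^{-1}$ and suppose $u + a \neq 0$. Then $D(u,b) = D(u+a,\,b - (u+a)^{-1})$, and $D(u,b)$ is fixed by $h = Q_{u+a}Q_u^{-1}$.
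\begin{proof}
By \eqref{eq star2}, $D(u+a,b)(x) = D(u,b)(x) + 2x$ and $D(u+a,(u+a)^{-1})(x) = 2x$. This is the first claim. Now apply it to $u_1 = u+a$ and $b_1 = b - u_1^{-1}$. By \eqref{eq hua2} and \eqref{eq star},
\[ u_2 := u_1 + b_1^{-1} = u + 2a + Q_au^{-1} = hu. \]
Moreover, $b_2 := b_1 - u_2^{-1}$ satisfies $Q_{u+a}b_2 = Q_{u+a}b - u_1 - u = Q_ub$, so $b_2 = h^\vee b$. Hence $D(u,b) = D(u_2,b_2) = hD(u,b)$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem smooth}
Suppose $p > 0$. Let $y \in U \setminus \Phi 1$, $t = y^{-1}$ and $r_y = D(y,1) - D(1,y)$. Then $r_y$ is fixed by $\alpha_{t^i}$ for all $i \geq 1$. If $p = 2$, it is also fixed by $\alpha_1$ and by $\ba_{t^i}$ for all $i \geq 1$.
\begin{proof}
By Lemma \ref{lem torus}, $D(y,1) = D(1+y,(1+t)^{-1})$. So $\Delta_{1+t}D(y,1) = 2(1+y)$, while $\Delta_1D(y,1) = 2y$. Hence $\Delta_tD(y,1) = 2 \cdot 1 = \Delta_tD(1,y)$, and $\alpha_t$ fixes $r_y$.

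Applying Lemma \ref{lem torus} to $D(y,\pm 1)$ and $D(1,\pm y)$ shows that $Q_{1 \pm t}$ fixes $r_y$. So the subspace $\{a \mid \alpha_ar_y = r_y\}$ is stable under $Q_{1\pm t}$. Now
\[ Q_{1\pm t}t^i = t^i \pm 2t^{i+1} + t^{i+2}; \]
this follows from \eqref{eq star} for $i = 0,-1$, and then for all $i$ since $Q_{1 \pm t}$ commutes with $Q_t$. If $p$ is odd, we conclude that the subspace contains all $t^i$ with $i \geq 1$. If $p = 2$, then $\Delta_1r_y = 2y - \Delta_1^2f_y = 0$, so it contains $1$ and $t$, and hence all $t^i$ with $i \geq 0$.

Finally, $jr_y = D(1,y) - D(t,y^2)$ is the vector field $r_1$ of the $t$-isotope, in which the $(-i)$-th power of $1$ is $t^{i+1}$. So for $p = 2$ it is fixed by $\alpha_{t^i}$ for all $i \geq 1$.
\end{proof}
\end{lemma}

\subsection{Long differences}

In this subsection $p > 0$. We set $\epsilon = 1$ if $p = 2$ and $\epsilon = 2$ if $p$ is odd.

\begin{lemma}\label{lem polarize}
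If $\Delta_{Q_eb}\Delta_e^\epsilon f_b = 0$ for all $e,b \in U$, then $Q$ is quadratic.
\begin{proof}
Fix $e \neq 0$. Replacing $b$ by $b + b'$ gives $\Delta_{Q_eb}\Delta_e^\epsilon f_{b'} = -\Delta_{Q_eb'}\Delta_e^\epsilon f_b$, which is additive in $b$. As $Q_e$ is bijective, $\Delta_u\Delta_v\Delta_e^\epsilon f_{b'} = 0$ for all $u,v$. This finishes the case $p = 2$.

Let $p$ be odd. The augmentation ideal $\mathfrak{i}$ of the group ring of a finite subgroup of $U_\infty$ is nilpotent, and $\Delta_{e+e'}^2 - \Delta_e^2 - \Delta_{e'}^2 \equiv 2\Delta_e\Delta_{e'}$ modulo $\mathfrak{i}^3$. So the $\Delta_e^2$ generate $\mathfrak{i}^2$, and all fourth differences of $f_b$ vanish. Therefore $\Delta_u\Delta_v\Delta_wf_b$ is a constant which is additive in each of $u,v,w$, and so changes sign under $(u,v,w) \mapsto (-u,-v,-w)$. Since $Q_{-x} = Q_x$, it is also invariant under this substitution. Hence it is $0$.
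\end{proof}
\end{lemma}

\begin{proposition}\label{prop growth}
Suppose that $Q$ is not quadratic. After passing to an isotope, there exist $y \in U^\#$ and a set $P$ of positive integers, meeting $\{n,n+1\}$ for each $n \geq 2$, such that $\bigl(\prod_{n \in F}\Delta_{y^n}\bigr)f_1 \neq 0$ for all finite $F \subset P$.
\begin{proof}
By Lemma \ref{lem polarize}, we can assume that $\Delta_y\Delta_1^\epsilon f_y \neq 0$ for some $y$, and then $y \notin \Phi 1$. Set $t = y^{-1}$. Let $\xi = r_y$ if $p = 2$, and $\xi = \Delta_1r_y = 2y - \Delta_1^2f_y$ if $p$ is odd. In both cases $\Delta_y\xi = -\Delta_y\Delta_1^\epsilon f_y \neq 0$, whereas $\xi$ is fixed by $\alpha_{t^i}$ for $i \geq 1$ by Lemma \ref{lem smooth}.

Let $\Gamma = \langle \alpha_{y^i},\ba_{y^i} \mid i \in \mathbb{Z}\rangle$, and let $\Gamma_0$ be the normal subgroup generated by the elements of finite order prime to $p$. We claim that $\alpha_y = Q_y\alpha_tQ_y^{-1}$ is congruent to $\alpha_t$ modulo $\Gamma_0$. If $p$ is odd, then $Q_y = \mu_y\mu_1 \in \Gamma_0$. If $p = 2$, then $(\alpha_x\ba_{x^{-1}})^3 = \mu_x^2 = 1$, so $\mu_x \equiv \alpha_x$ for $x = 1,y$, and $Q_y \equiv \alpha_y\alpha_1$ commutes with $\alpha_t$. This proves the claim. It follows that $\xi$ has nonzero image in the $\Gamma$-module $\overline{\cM} = \cM/\cM^{\Gamma_0}$. This module has no nonzero $\Gamma$-fixed vector: if $\eta$ represents a fixed vector, then $g \mapsto g\eta - \eta$ is a homomorphism from $\Gamma_0$ to a group of exponent $p$, hence trivial.

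Set
\[ I_n = \langle \alpha_{y^i},\ \ba_{y^{-k}} \mid i \leq n < k\rangle. \]
We first find a nonzero $I_0$-fixed $\eta_0 \in \overline{\cM}$ in the image of $\Lambda\xi$. If $p = 2$, the image of $\xi$ will do by Lemma \ref{lem smooth}. If $p$ is odd, write $f^\lambda = \alpha_{-\lambda 1}f_y$ for $\lambda \in \Phi$, and $f^\infty = y$. The span $S$ of the $\alpha_{\lambda 1}\xi$ consists of all
\[ \textstyle\sum_\lambda c_\lambda f^\lambda + c_\infty f^\infty \quad\text{with}\quad \sum_\lambda c_\lambda(T+\lambda)^2 + c_\infty = 0 \text{ in } \Phi[T]. \]
Since $jf^\lambda = -\lambda^2f^{1/\lambda}$ for $\lambda \in \Phi^\times$ and $jf^0 = -f^\infty$, the space $S$ is stable under $j$. It is fixed elementwise by the $\alpha_{t^i}$ with $i \geq 1$, and thus also by the $\ba_{t^i}$. We take for $\eta_0$ a nonzero $\alpha_1$-fixed vector in the image of $S$.

Suppose that $\eta_{n-1} \neq 0$ is fixed by $I_{n-1}$. Let $k_n < p$ be maximal such that $\eta_n := \Delta_{y^n}^{k_n}\eta_{n-1} \neq 0$. Clearly $\eta_n$ is fixed by $\alpha_{y^i}$ for $i \leq n$. For $k > n$ and $x = \lambda y^n \neq 0$, Equation \eqref{eq conj} gives
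\[ \alpha_x\ba_{y^{-k}}\alpha_{-x} = \ba_{\lambda^{-1}y^{-n}}\,\alpha_{-\lambda^2y^{2n-k}}\,\ba_{-\lambda^{-1}y^{-n}} \in I_{n-1}. \]
So $\ba_{y^{-k}}$ fixes all $\alpha_{\lambda y^n}\eta_{n-1}$, and $\eta_n$ is fixed by $I_n$.

If $k_n = k_{n+1} = 0$, then $\eta_{n-1}$ is fixed by $I_{n-1}$ and $I_{n+1}$. It is then fixed by $\mu_{y^{n+1}}\mu_{y^n} = Q_y$, and so by $\Gamma$, which is impossible. Hence $P = \{n \mid k_n > 0\}$ meets each $\{n,n+1\}$ with $n \geq 1$.

Since $\xi \in \Lambda f_1 + \Lambda f_y + U$, one of $f_1,f_y$ is not killed by any of the products $\prod_{n \in F}\Delta_{y^n}$ with $F \subset P$ finite. If it is $f_y$, we pass to the $t$-isotope. There $f_y$ takes the role of $f_1$ and $y^n$ is the $(n+1)$-th power of $1$, so we replace $P$ by $P+1$.
\end{proof}
\end{proposition}

\subsection{From annihilators to covering pairs}

For $b \in U$, let $J_b$ be the ideal of all $\pi \in \Lambda$ such that $\pi f_b$ is affine on $U$. We have $J_b \cap J_c \subseteq J_{b+c}$ and $J_{\lambda b} = J_b$ for $\lambda \in \Phi^\times$. By \eqref{eq star2}, $\Delta_{\lambda b^{-1}} \in J_b$ for all $\lambda \in \Phi$. Decomposing $b$ by the second formula in \eqref{eq hua2} with $x = b^{-1}$, and computing modulo $\Delta_{b^{-1}}$, we find
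\begin{equation}\label{eq Jb}
\Delta_z\Delta_{Q_b^{-1}z^{-1}} \in J_b \qquad (b,z \in U^\#).
\end{equation}
For $u \in U$ we define an ideal $\fj(u)$. If $p = 0$, it is generated by the $\Delta_{\lambda u}$ with $\lambda \in \Phi$. If $p > 0$, it is the sum of the ideals $J_w\Delta_{w^{-1}}\Delta_{Q_wu}$ with $w \in U^\#$. In both cases $\fj(u+u') \subseteq \fj(u) + \fj(u')$ and $\fj(\lambda u) \subseteq \fj(u)$.

\begin{lemma}\label{lem ju}
For $u \in U^\#$, we have $\fj(u) \subseteq J_1 + J_{u^{-1}}$.
\begin{proof}
This is clear if $p = 0$. Let $p > 0$ and $w \in U^\#$; we may assume $w \neq u^{-1}$. Set $z = w^{-1}$ and $a = (u^{-1} - w)^{-1}$. Then $J_w\Delta_a \subseteq J_{u^{-1}}$, and $Q_wu = w - (z+a)^{-1}$ by \eqref{eq hua}. Hence $J_w\Delta_z\Delta_{Q_wu}$ is contained in
\[ J_w\Delta_z\Delta_w + J_w\Delta_{z+a}\Delta_{(z+a)^{-1}} + J_w\Delta_a, \]
and the first two ideals lie in $J_1$ by \eqref{eq Jb}.
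\end{proof}
\end{lemma}

\begin{lemma}\label{lem nonnil}
Suppose that $Q$ is not quadratic. After passing to an ultrapower and an isotope, there exist $u,u' \in U$ such that no power of $\fj(u) + \fj(u')$ is contained in $J_1$.
\begin{proof}
First let $p = 0$, and suppose that each $J_b$ contains a power of each $\Delta_u$. Then $(m,n) \mapsto Q_{mx+nu}b$ is a polynomial function on $\mathbb{Z}^2$, homogeneous of degree $2$. So $Q_{x+u} + Q_{x-u} = 2Q_x + 2Q_u$ for all $x,u$, and $Q$ is quadratic. Therefore some $J_b$ contains no power of some $\Delta_u$, and we pass to the $b^{-1}$-isotope.

Now let $p > 0$, and take $y$ and $P$ from Proposition \ref{prop growth}. Equation \eqref{eq Jb} with $b = y^{-n}$ shows that
\begin{equation}\label{eq quadruple}
\Delta_{y^{n-d}}\Delta_{y^{n+d}}\Delta_{y^n}\Delta_{y^{N-2n}} \in \fj(y^N).
\end{equation}
Fix $k$. By van der Waerden's theorem, $P$ contains $k$ disjoint progressions $\{n_i - d_i,n_i,n_i+d_i\}$ with $d_i > 0$, say in $[1,\ell]$. For $N > 3\ell$, choose $N_i \in \{N,N+1\}$ with $N_i - 2n_i \in P$. These $k$ numbers are distinct and exceed $\ell$. So the product $\pi$ of the corresponding $k$ elements \eqref{eq quadruple} has the form $\prod_{n \in F}\Delta_{y^n}$ with $F \subset P$. As $\pi f_1$ survives two further differences, $\pi \notin J_1$.

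For each $k$, the existence of such a product is a first order property of $(y^N,y^{N+1})$, and it holds for all large $N$. In the ultrapower, we can therefore take $u = (y^N)_N$ and $u' = (y^{N+1})_N$.
\end{proof}
\end{lemma}

\begin{theorem}\label{thm covering}
If $Q$ is not quadratic, then some ultrapower of $\mathbb{M}$ has a covering pair.
\begin{proof}
Take $u,u'$ as in Lemma \ref{lem nonnil}. By Zorn's lemma, there is a maximal set $\cF$ of ideals of $\Lambda$ which is closed under products and under passing to larger ideals, contains $\fj(u) + \fj(u')$, and does not contain $J_1$. If $\mathfrak{a},\mathfrak{a}' \notin \cF$, then by maximality $\mathfrak{a}^k\mathfrak{f} \subseteq J_1$ and $\mathfrak{a}'^k\mathfrak{f} \subseteq J_1$ for some $k$ and some $\mathfrak{f} \in \cF$. So $(\mathfrak{a}+\mathfrak{a}')^{2k}\mathfrak{f} \subseteq J_1$, and $\mathfrak{a}+\mathfrak{a}' \notin \cF$.

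Consequently,
\[ V = \{x \mid \fj(x) \notin \cF\} \quad\text{and}\quad W = \{b \mid J_b \in \cF\} \]
are subspaces. They are proper, since $1 \notin W$ and since $u,u'$ do not both lie in $V$. If $x \notin V$, then $J_1 + J_{x^{-1}} \in \cF$ by Lemma \ref{lem ju}, so that $x^{-1} \in W$.
\end{proof}
\end{theorem}

\section{From covering pairs to valuation pairs}\label{se:valuation}

In this section, we attach a filtration to a covering pair and prove that inversion is continuous for it. This will produce a valuation pair.

\subsection{Closed pairs and their filtrations}

\begin{definition}
A covering pair $(V,W)$ is \textit{closed} if $V$ is spanned by $(U \setminus W)^{-1}$ and $W$ is spanned by $(U \setminus V)^{-1}$.
\end{definition}

Valuation pairs are closed. Any covering pair can be shrunk to a closed one, by first replacing $V$ by the span of $(U \setminus W)^{-1}$ and then $W$ by the span of $(U \setminus V)^{-1}$. If $(V,W)$ and $(V',W')$ are closed, then $V \subseteq V'$ if and only if $W' \subseteq W$; we refer to this as \textit{duality}.

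\begin{lemma}\label{lem key}
Let $(V,W)$ be closed and $x \in U^\#$. If $x \notin V$, then $Q_x^{-1}V \subseteq W$. If $x^{-1} \notin W$, then $Q_xW \subseteq V$.
\begin{proof}
Let $x \notin V$ and $c \in (U \setminus W)^{-1}$. Since $x^{-1} \in W$, the element $c' = (c^{-1} - x^{-1})^{-1}$ lies in $V$. So $x + c' \notin V$, and $Q_x^{-1}c = x^{-1} - (x+c')^{-1} \in W$ by \eqref{eq hua}. The second claim is the first one for the pair $(W,V)$.
\end{proof}
\end{lemma}

\begin{construction}\label{con filtration}
Let $(V,W)$ be a closed pair with $1 \notin W$, and let $t \in U^\#$ with $t^{-1} \notin V$. For $k \in \mathbb{Z}$, set
\[ L_{2k} = Q_t^kV, \qquad L_{2k+1} = Q_t^kW. \]
Each $(L_i,L_{1-i})$ is a closed pair. Lemma \ref{lem key} gives $Q_tV \subseteq W \subseteq V$, so that $L_{i+1} \subseteq L_i$. Moreover, $t^i \in L_i \setminus L_{i+1}$.
\end{construction}

\subsection{Continuity of the inversion}

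We keep the notation of Construction \ref{con filtration}. We consider sequences indexed by $m \in \mathbb{N}$, operate on them termwise, and only require statements about them to hold for almost all $m$.

\begin{definition}
A sequence $z$ in $U$ is \textit{null} if $z^{-1} \notin L_i$ for each $i$. A sequence $h$ in $H$ is \textit{equicontinuous} if for each $k$ there is an $N$ with $hL_N \subseteq L_k$.
\end{definition}

A null sequence lies in each $L_i$, but we do not know yet that sums of null sequences are null. If $z$ is null and $b$ is a sequence in some $L_i$, then $z^b$ is null. By duality, $hL_N \subseteq L_k$ means that $L_{1-k} \subseteq h^\vee L_{1-N}$. So equicontinuous sequences map null sequences to null sequences.

Let $\cA$ be the set of all $a \in U^\#$ such that neither $a$ nor $a^{-1}$ lies in $\bigcap_iL_i$, and such that $Q_a$ commutes with a positive power of $Q_t$. This set contains $1$ and is stable under $j$ and $Q_t^{\pm 1}$. For $a \in \cA$, Lemma \ref{lem key} gives $Q_a^{\pm 1}L_i \subseteq L_{1-i}$ for some $i$. Because of the commutation, there is a constant $c$ with
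\begin{equation}\label{eq bounded}
Q_a^{\pm 1}L_k \subseteq L_{k-c} \quad\text{for all } k \in \mathbb{Z}.
\end{equation}

\begin{lemma}\label{lem continuity}
Let $a \in \cA$ and let $\delta$ be a sum of $n$ null sequences. Then
\begin{enumerate}
\item[(a)] $(a+\delta)^{-1} - a^{-1}$ is a sum of $n$ null sequences;
\item[(b)] $Q_{a+\delta}$ and $Q_{a+\delta}^{-1}$ are equicontinuous.
\end{enumerate}
\begin{proof}
For $n = 0$, use \eqref{eq bounded}. If both statements hold for $n$, then (a) holds for $n+1$, because
\[ (a+\delta+z)^{-1} = (a+\delta)^{-1} - Q_{a+\delta}^{-1}\bigl(z^{(a+\delta)^{-1}}\bigr). \]
It remains to deduce (b) for $n \geq 1$ from (a) for $n$. Write $a' = a + \delta$. It is sufficient to treat $Q_{a'}$, since $a'^{-1}$ is of the same form by (a).

Fix $i$ with $a \notin L_i$. Then $a' \notin L_i$, so that
\begin{equation}\label{eq crude}
a'^{-1} \in L_{1-i} \quad\text{and}\quad Q_{a'}^{-1}L_i \subseteq L_{1-i}.
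\end{equation}
Let $k \geq i$. Choose $l$ large such that $Q_t^l$ commutes with $Q_a$, and set $x_0 = Q_t^la \in \cA$ and $x = x_0 - a$. As $l$ grows, $x_0$ runs through a null sequence. So we can assume that $x_0^{-1} \notin L_{1-k}$ and, by (a), that neither $x$ nor $x^{-1}$ lies in $\bigcap_iL_i$. Since $Q_{x_0} = Q_t^{2l}Q_a$, Equation \eqref{eq commute} shows that $Q_x$ commutes with $Q_t^{2l}$. Hence $x \in \cA$. By \eqref{eq hua2}, also
\[ y := (x^{-1} + a^{-1})^{-1} = a - Q_ax_0^{-1} = Q_t^{-l}x \in \cA. \]
The elements $x_0$, $x$ and $y$ do not depend on $m$.

Again by \eqref{eq hua2},
\[ Q_{a'}^{-1}(x^{-1} + a'^{-1})^{-1} = a'^{-1} - (x_0 + \delta)^{-1}. \]
By (a), applied to $a$ and then to $y^{-1}$, we have $(x^{-1} + a'^{-1})^{-1} \in y + L_i$. By (a), applied to $x_0$, we have $(x_0+\delta)^{-1} \notin L_{1-k}$. Combining this with \eqref{eq crude} gives $Q_{a'}^{-1}y \notin L_{1-k}$, that is, $y \notin Q_{a'}L_{1-k}$. Lemma \ref{lem key} for the closed pair $(Q_{a'}L_{1-k},\,Q_{a'}^{-1}L_k)$ now yields
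\[ Q_{a'}L_{1-k} \subseteq Q_yQ_{a'}^{-1}L_k \subseteq Q_yL_{1-i} \subseteq L_{1-N}, \]
where $N$ comes from \eqref{eq bounded} and is independent of $m$. By duality, $Q_{a'}L_N \subseteq L_k$.
\end{proof}
\end{lemma}

\begin{theorem}\label{thm valuation}
If $\mathbb{M}$ has a covering pair, then some ultrapower of $\mathbb{M}$ has a valuation pair.
\begin{proof}
Take a closed pair $(V,W)$. In the $e$-isotope with $e^{-1} \notin W$, we are in the situation of Construction \ref{con filtration} for a suitable $t$. Pass to an ultrapower and shrink the resulting pair to a closed one. This does not enlarge the ultrapowers of the $L_i$, and none of these contains $(t^{-m})_m$. So we can assume that $O = \bigcup_iL_i$ is a proper subspace.

Set $Z = (X \setminus O)^{-1}$. This set contains $0$, does not contain $1$, and is stable under scalars and under $Q_t^{\pm 1}$. We show that it is closed under addition; then $(Z,O)$ is a valuation pair.

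Let $z,z' \in Z$ and suppose that $\delta = z + z' \notin Z$. Then $\delta^{-1}$ lies in some $L_i$, so it is a finite sum of elements of $(U \setminus L_{1-i})^{-1}$. Hence $(Q_t^m\delta^{-1})_m$ is a finite sum of null sequences. Its termwise inverse $(Q_t^{-m}z + Q_t^{-m}z')_m$ is a sum of two null sequences. By \eqref{eq hua2} and Lemma \ref{lem continuity}(a), we obtain for large $m$ that
\[ 1 = (1 + Q_t^m\delta^{-1})^{-1} + (1 + Q_t^{-m}\delta)^{-1} \equiv 1 + 1 \pmod{L_1}. \]
This contradicts $1 \notin L_1$.
\end{proof}
\end{theorem}

\section{Valuation pairs force quadratic Hua maps}\label{se:quadratic}

In the first subsection, we obtain a topology from a valuation pair. The next three subsections are devoted to a local statement, Proposition \ref{prop local}, about a single small element $t$. In the last subsection, we apply it to finitely many small elements at once.

\subsection{Balls}

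If $(V,W)$ is a valuation pair, we call $V$ a \textit{ball} and write $V^\circ = W$. For $w \in W$, the map $v \mapsto v^w$ permutes $V$. So \eqref{eq add} and \eqref{eq hua} give
\begin{equation}\label{eq ball}
\beta(v,w)V = V \ \ (v \in V,\ w \in W), \qquad (x+V)^{-1} = x^{-1} + Q_x^{-1}V \ \ (x \notin V).
\end{equation}

\begin{lemma}\label{lem topology}
If $\mathbb{M}$ has a valuation pair, then there is a nonempty set $\cC$ of balls with the following properties. It is stable under $V \mapsto V^\circ$ and under all $Q_x$ with $x \neq 0$. Any two members have an upper and a lower bound in $\cC$. Finally, $\bigcap\cC = 0$ and $\bigcup\cC = U$.
\begin{proof}
Suppose that $V_1,V_2 \subseteq V_0$ are balls. A group is not the union of two proper subgroups, so there is a $c \neq 0$ with $c^{-1} \notin V_1^\circ \cup V_2^\circ$. By Lemma \ref{lem key}, $Q_cV_0^\circ \subseteq V_1 \cap V_2$. Together with duality, this shows that two balls have a common upper bound if and only if they have a common lower bound. This is therefore an equivalence relation, and we let $\cC$ be an equivalence class.

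For $V \in \cC$ and $x \neq 0$, the ball $Q_xV^\circ$ is comparable with $V$ by Lemma \ref{lem key}, so it lies in $\cC$. Taking $x = 1$ gives $V^\circ \in \cC$, and then $Q_xV \in \cC$. Finally, $x$ lies in exactly one of $V$ and $Q_xV^\circ$.
\end{proof}
\end{lemma}

Let $T$ be an indeterminate, and set
\[ \Pi = \{0,\ 1,\ T,\ 1+T,\ T+T^2\} \subset \Phi[T]. \]
A \textit{copy of $\Pi$} is a set $s_0 + f\Pi$ with $s_0,f \in \Phi[T]$ and $f \neq 0$.

\begin{proposition}\label{prop local}
Let $(V,W)$ be a valuation pair with $1 \notin W$, and let $0 \neq t \in W$. Let $\varphi \colon \Phi[T^{\pm 1}] \to U$ be the linear map with $\varphi(T^i) = t^i$. There is a set of elements of $U$, called good, with the following properties.
\begin{enumerate}
\item[(a)] If $c$ is good, then $Q_{t,c}1 - Q_{t,1}c \in Q_tW$.
\item[(b)] For each $y \in U$, the set of $s \in \Phi[T]$ for which $(\varphi(s) - y)^{-1}$ is not good is a union of five sets, none of which contains a copy of $\Pi$.
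\end{enumerate}
\end{proposition}

To prove this, we take the balls $L_i$ of Construction \ref{con filtration} and replace $U$ and the $L_i$ by their ultrapowers. This convention is in force until the end of \S\ref{ss:many}. We set
\[ Z = \textstyle\bigcap_{i \in \mathbb{Z}}L_i, \qquad O = \bigcup_{i \in \mathbb{Z}}L_i. \]
Then $(Z,O)$ is a valuation pair and $Z \subseteq O$.

\subsection{The field generated by a small element}

Let $K = \Phi(T)$, with its $T$-adic valuation $\ord$. Note that $\varphi(g) \in L_i$ if and only if $\ord g \geq i$. We say that $x \in U$ \textit{approximates $r \in K$ to order $N$} if there is a $g \in \Phi[T^{\pm 1}]$ with $x - \varphi(g) \in L_N$ and $\ord(r - g) \geq N$. Let $[r]$ be the set of all $x$ which approximate $r$ to every order, and let $[\infty] = X \setminus O$. We call these sets \textit{classes}.

\begin{lemma}\label{lem field}
The classes $[r]$ with $r \in K$ are distinct cosets of $Z$ in $O$. We have $[r] + [r'] = [r+r']$ for $r,r' \in K$, and $[r]^{-1} = [1/r]$ for $r \in K \cup \{\infty\}$.
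\begin{proof}
Let $\ord r = i$, and suppose that $x$ approximates $r$ to order $i+n$ with $n \geq 1$. We show by induction on $n$ that $x^{-1}$ approximates $1/r$ to order $-i+n$. Let $r_1$ be the leading term of $r$, and set $r_2 = r - r_1$, $a = \varphi(r_1)$ and $z = x - a$. By \eqref{eq hua},
\[ x^{-1} = a^{-1} - Q_a^{-1}(z^{-1} + a^{-1})^{-1}. \]
Here $Q_a^{-1}$ maps $L_k$ to $L_{k-2i}$, and corresponds under $\varphi$ to multiplication by $r_1^{-2}$. If $\ord r_2 \geq i+n$, then $z$ and $z^{a^{-1}}$ lie in $L_{i+n}$, and we are done. Otherwise $\ord r_2 = i+d$ with $1 \leq d < n$. Applying the induction hypothesis twice, with $n-d$, shows that $(z^{-1} + a^{-1})^{-1}$ approximates $(1/r_2 + 1/r_1)^{-1}$ to order $i+n$. The claim follows.

So $[r]^{-1} = [1/r]$ for $r \neq 0$. Clearly $[0] = Z$, $[r] + [r'] \subseteq [r+r']$ and $\varphi(g) \in [g]$, and $0 \in [r]$ only if $r = 0$. By the Euclidean algorithm, no class is empty. The lemma follows.
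\end{proof}
\end{lemma}

Let $\hat K = \bigcup_{r \in K}[r]$, and let $\cE$ be the group generated by $j$ and the $\alpha_x$ with $x \in \hat K$. By Lemma \ref{lem field}, $\cE$ permutes the classes transitively, through M\"obius transformations of $K \cup \{\infty\}$. It contains $-1 = \mu_1j$ and $Q_x = \mu_x\mu_1$ for $x \in \hat K \setminus Z$. Let $\cN$ be the normal closure of $\{\alpha_z \mid z \in Z\}$ in $\cE$. This group stabilizes each class.

\begin{definition}
An element $c \in O$ is \textit{good} if $\cN$ stabilizes $c + Z$.
\end{definition}

The elements of $\hat K$ are good, and the set of good elements is stable under the stabilizer of $\infty$ in $\cE$.

\begin{lemma}\label{lem good}
An element $c \in O$ is good if and only if $Q_{c-x}Z \subseteq Z$ for all $x \in \hat K$.
\begin{proof}
Each element of $\cE$ has the form $\alpha_xjg$ or $\ba_zg$, with $x \in \hat K$, $z \in Z$ and $g \in \cE$ fixing $\infty$. The linear part of such a $g$ preserves $Z$. So $\cN$ is generated by the $\alpha_z$ and the $\alpha_x\ba_z\alpha_{-x}$. The latter maps $c$ to $c - Q_{c-x}(z^{c-x})$, and $z \mapsto z^{c-x}$ permutes $Z$. As the stated condition only depends on $c + Z$, the lemma follows.
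\end{proof}
\end{lemma}

\subsection{First order expansion at a good element}

\begin{lemma}\label{lem sum}
Let $c$ be good and let $g = -Q_t^{-1}Q_{1+t}$. For each $s \in Z$, the map $\ba_s$ stabilizes $c + gc + Z$.
\begin{proof}
Set $\theta = \beta(c,s)^{-1}$. By \eqref{eq add}, $(c+c')^s = c^s + \theta(c'^{\,s^c})$, where $c^s \in c + Z$ and $s^c \in Z$. So for good $c'$ we have
\begin{equation}\label{eq theta}
\ba_s(c + c' + Z) = c^s + \theta(c' + Z).
\end{equation}
If $c' \in \hat K$ or $c' = -c$, then $c + c'$ is good as well, and \eqref{eq theta} shows that $\theta$ stabilizes $c' + Z$. Moreover, $\theta O = O$ by \eqref{eq ball}. Hence $\theta$ stabilizes $c + Z$ and every class, and $\theta^\vee$ also stabilizes every class. It follows that $\theta\alpha_x\theta^{-1} \in \cN\alpha_x$ and $\theta\ba_x\theta^{-1} \in \cN\ba_x$ for $x \in \hat K$.

Since $-g$ is a product of such root elements, $\theta g\theta^{-1} \in \cN g$. As $gc$ is good, $\theta$ therefore stabilizes $g(c+Z) = gc + Z$. Now apply \eqref{eq theta} with $c' = gc$.
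\end{proof}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop local}(a)]
Set $\rho(c) = Q_{t,c}1 - Q_{t,1}c$. We show that $\rho(c) \in Z$ if $c$ is good; this is sufficient since $Z \subseteq L_3$.

The map $Q_{1+t} = \beta(1,t) = \beta(t,1)$ preserves $L_0$ and $L_1$ by \eqref{eq ball}, and hence all $L_i$. So $h_0 = Q_tQ_{1+t}^{-1}$ maps $L_i$ onto $L_{i+2}$. Let $h$ be the automorphism of the ultrapower given by the sequence $(h_0^m)_m$. Then $hO \subseteq Z$, and $h$ commutes with $Q_t$ and $Q_{1+t}$. The relations
\[ (hx)^{-1} = h^{-1}x^{-1}, \qquad Q_{hx} = hQ_xh, \qquad \rho(hx) = h\rho(x) \]
hold because they hold for all powers of $h_0$; for the last one, apply Lemma \ref{lem torus} to $D(t,1)$.

Let $a$ be one of $t$, $1+t$ and $a_0 = t^{-1} - (1+t)^{-1}$. Note that $a_0^{-1} = t + t^2$ and $Q_{a_0}^{-1} = Q_tQ_{1+t}$, so $h$ commutes with $Q_a$. By \eqref{eq hua}, we have for all $v \in O$ that
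\begin{equation}\label{eq scaled}
(a + hv)^{-1} = a^{-1} - hQ_a^{-1}(v^s), \qquad\text{where } s = ha^{-1} \in Z.
\end{equation}
Set $x = t + hc$. Since $c$ is good, \eqref{eq scaled} gives
\[ x^{-1} - (1+x)^{-1} = a_0 + h\delta \quad\text{with}\quad \delta \in Q_{1+t}^{-1}c - Q_t^{-1}c + Z. \]
By Lemma \ref{lem sum}, applied to the good element $Q_{1+t}^{-1}c$, we have $\delta^s \in \delta + Z$ for all $s \in Z$. So \eqref{eq hua2} and \eqref{eq scaled} yield
\[ x + Q_x1 = (a_0 + h\delta)^{-1} \equiv t + t^2 + h(Q_{1+t}c - Q_tc) \pmod{hZ}. \]
Moreover, $Q_{hc}1 = hQ_c(h1) \in hZ$ by Lemma \ref{lem good}. Hence
\[ Q_{t,hc}1 \equiv h(Q_{1+t}c - Q_tc - c) = Q_{t,1}hc \pmod{hZ}. \]
This says that $h\rho(c) = \rho(hc) \in hZ$.
\end{proof}

\subsection{Existence of good elements}\label{ss:many}

Let $y \in O \setminus \hat K$, so that $y$ lies in no class. We parametrize the root group $U_y$ by $b \mapsto \gamma_b = \alpha_y\ba_b\alpha_{-y}$. For $r \in K \cup \{\infty\}$, let $Y_r(y)$ be the stabilizer of $[r]$ in $U_y$.

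\begin{lemma}\label{lem Yr}
If $\gamma_b$ maps one point of $[r]$ into $[r]$, then $\gamma_b \in Y_r(y)$. In terms of the parameter $b$, we have $Y_\infty(y) = Z$, and $Y_r(y) = Q_{x-y}^{-1}Z$ for $r \in K$ and $x \in [r]$.
\begin{proof}
We have $\gamma_bx = y + ((x-y)^{-1} + b)^{-1}$. For $x \in [\infty]$, this lies in $[\infty]$ if and only if $b \in Z$. For $x \in [r]$ with $r \in K$, it lies in $x + Z$ if and only if $b \in Q_{x-y}^{-1}Z$, by \eqref{eq ball}. This subgroup does not depend on $x \in [r]$, by \eqref{eq Qsum} and \eqref{eq ball}.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem frame}
If $\gamma \in U_y$ stabilizes $[s]$ for all $s$ in a copy of $\Pi$, then it stabilizes every class.
\begin{proof}
Let $F = \{r \mid \gamma \in Y_r(y)\}$. Suppose first that $\infty \in F$. Then $\ba_z\gamma$ fixes $\infty$ for some $z \in Z$, so it is affine on $U$. By Lemma \ref{lem Yr}, it follows that $r_1 + r_2 - r_3 \in F$ for all $r_i \in F \cap K$. Conjugating by $\cE$, we see that $F$ has the following property: if a M\"obius transformation $\sigma$ maps a point of $F$ to $\infty$, then $\sigma(F) \cap K$ is empty or a coset of an additive subgroup.

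We show that a subset $F$ of $K \cup \{\infty\}$ with this property, containing a copy of $\Pi$, is everything. As the property is invariant under $\mathrm{PGL}_2(K)$, we may assume that $\Pi \subseteq F$. Taking $\sigma(r) = 1/r$ and using $1/(1+T) + 1/(T+T^2) - 1/T = 0$, we find $\infty \in F$. Hence $F \cap K$ and $F^{-1} \cap K$ are additive groups. By Hua's identity in $K$, the set $F \cap K^\times$ is closed under $(r,r') \mapsto r^2/r'$. It therefore contains all powers of $T$, so all nonzero polynomials with integer coefficients, and so all quotients $f/g = f^2/(fg)$ of these.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem index}
If a ball $B$ does not contain $O$, then $A = B \cap O$ has infinite index in $O$.
\begin{proof}
Suppose that the index is finite. Take $n \in O \setminus B$, say $n \in L_{1-N}$. By Lemma \ref{lem key}, $Q_nL_N \subseteq O$ and $Q_n^{-1}B \subseteq B^\circ$. Since $\varphi(T^N\Phi[T])$ is an infinite subgroup of $L_N$, it contains an $x \neq 0$ with $Q_nx \in B$, and then $x \in B^\circ$. Similarly, $A$ contains a nonzero $x' \in \varphi(\Phi[T])$.

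Both $x$ and $x'$ lie in $\hat K \setminus Z$, so $g = Q_{x'}Q_x$ is an automorphism of $O$. By Lemma \ref{lem key}, $Q_xB \subseteq B^\circ$ and $Q_{x'}B^\circ \subseteq B$. Hence $gA \subseteq A$ and $Q_{x'}x \in A$. But $Q_{x'}x = gx^{-1} \notin gA$, because $x^{-1} \notin B$. This is impossible, since $A$ and $gA$ have the same finite index in $O$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop local}(b)]
Write $c_s = (\varphi(s) - y)^{-1}$. If $y$ lies in a class, then $c_s \in \hat K$ for all but at most one $s$, and we are done. So let $y \in O \setminus \hat K$, and write $Y_r = Y_r(y)$.

By Lemmas \ref{lem good} and \ref{lem Yr}, an element $c \in O \setminus \hat K$ is good if and only if $Y_\infty(c) \subseteq Y_r(c)$ for all $r$. The element $j\alpha_{-\varphi(s)}$ of $\cE$ maps $[s]$ to $[\infty]$ and $y$ to $-c_s$. So $c_s$ is good if and only if $Y_s \subseteq Y_r$ for all $r$. By Lemma \ref{lem frame}, it is enough to ask this for $r \in \Pi$. The remaining $s$ thus form the union of the five sets
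\[ S_\pi = \{s \in \Phi[T] \mid Y_s \not\subseteq Y_\pi\}, \qquad \pi \in \Pi. \]

Suppose that $S_\pi$ contains a copy $\Pi'$ of $\Pi$. We view the $Y_r$ as balls, by Lemma \ref{lem Yr}. For $s \in \Pi'$, we have $Y_\pi^\circ \not\subseteq Y_s^\circ$ by duality. Since $Y_\pi^\circ$ is an $H$-translate of $O$, Lemma \ref{lem index} shows that $Y_s^\circ \cap Y_\pi^\circ$ has infinite index in $Y_\pi^\circ$. A group is not a finite union of subgroups of infinite index \cite{Neu54}, so there is an $n \in Y_\pi^\circ$ outside all these $Y_s^\circ$. Then $b = n^{-1}$ lies in $Y_s$ for all $s \in \Pi'$, but not in $Y_\pi$. This contradicts Lemma \ref{lem frame}.
\end{proof}

\subsection{Proof of the Main Theorem}

We use the Hales--Jewett theorem \cite{HJ63}: given a finite alphabet and a finite set of colours, there is an $\ell$ such that each colouring of the words of length $\ell$ has a monochromatic combinatorial line. Such a line is obtained by fixing the letters outside a nonempty set $I$ of positions, and putting one variable letter in all positions of $I$.

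\begin{theorem}\label{thm quadratic}
If $\mathbb{M}$ has a valuation pair, then $Q$ is quadratic.
\begin{proof}
Suppose not. Then there are $u_1,u_2,u_3,b \in U$ such that the linear map
\[ d = Q_{u_1+u_3,u_2} - Q_{u_1,u_2} - Q_{u_3,u_2} \]
satisfies $d(b) \neq 0$. Let $F$ be the set of nonzero sums of subfamilies of $(u_1,u_2,u_3)$. By Lemma \ref{lem topology}, we can choose $B_0 \in \cC$ with $d(b) \notin B_0$, and then $B \in \cC$ with
\[ B \subseteq B_0, \qquad B \cap F = \emptyset, \qquad b \in B^\circ, \qquad Q_uQ_bB \subseteq B_0 \ \ (u \in F). \]
For $s \in B$, we have $b^s = b - Q_b(s^b) \in b + Q_bB$. As $d$ is a signed sum of maps $Q_u$ with $u \in F$, it follows that
\begin{equation}\label{eq notsmall}
d(b^s) \notin B_0 \quad\text{for all } s \in B.
\end{equation}
Next, choose $n_0$ outside a member of $\cC$ which contains $u_3$ and all $Q_uB^\circ$ with $u \in F$. Set $\mathcal{I} = \{n_0,\,n_0+u_3\} \times F$.

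For $\iota = (n,u) \in \mathcal{I}$, we consider the $u^{-1}$-isotope. There, $(B^\circ,Q_u^{-1}B)$ is a valuation pair whose second member contains $t = n^{-1}$ and does not contain the unit $u^{-1}$. So Proposition \ref{prop local} applies. It provides a linear map $\varphi_\iota$, with $\varphi_\iota(T\Phi[T]) \subseteq Q_u^{-1}B$, and a notion of $\iota$-good elements.

We claim that $b^s$ is $\iota$-good for all $\iota$ simultaneously, for some $s \in B$. For a word $\omega$ of length $\ell$ over the alphabet $\Pi^{\mathcal{I}}$, set
\[ s_\iota(\omega) = \sum_{i=1}^\ell T^i\omega_{i,\iota}, \qquad s(\omega) = \sum_{\iota = (n,u)}Q_u\varphi_\iota(s_\iota(\omega)) \in B. \]
In the isotope belonging to $\iota = (n,u)$, the inverse of $b^{s(\omega)}$ is
\[ Q_u^{-1}(b^{-1} + s(\omega)) = \varphi_\iota(s_\iota(\omega)) - y, \]
where $y$ only depends on the coordinates of the letters other than $\iota$. Suppose that the claim fails. Colour $\omega$ by an $\iota$ for which $b^{s(\omega)}$ is not $\iota$-good, together with the number of one of the five sets of Proposition \ref{prop local}(b) which contains $s_\iota(\omega)$. For large $\ell$ there is a monochromatic line, say with index $\iota$. Vary only the $\iota$-coordinate of its variable letter. Then $y$ stays fixed, while $s_\iota(\omega)$ runs through a copy of $\Pi$ with $f = \sum_{i \in I}T^i$. This contradicts Proposition \ref{prop local}(b), and proves the claim.

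Let $c = b^s$ be as in the claim. For $(n,u) \in \mathcal{I}$, Proposition \ref{prop local}(a) reads
\[ Q_{n^{-1},c}\,u - Q_{n^{-1},u^{-1}}Q_uc \in Q_n^{-1}B. \]
Applying $Q_n$ and using \eqref{eq Qsum}, we obtain
\[ Q_{n,u}c \equiv Q_nQ_{n^{-1},c}\,u \pmod{B}. \]
This also holds for $u = 0$, and the right-hand side is additive in $u$. So if $n \in \{n_0,n_0+u_3\}$ and $u,u',u+u' \in F \cup \{0\}$, then
\[ (\Delta_u\Delta_{u'}f_c)(n) = (Q_{n,u+u'} - Q_{n,u} - Q_{n,u'} + Q_{u,u'})c \equiv Q_{u,u'}c \pmod{B}. \]
Substituting this in
\[ (\Delta_{u_1+u_3}\Delta_{u_2}f_c)(n_0) = (\Delta_{u_1}\Delta_{u_2}f_c)(n_0+u_3) + (\Delta_{u_3}\Delta_{u_2}f_c)(n_0) \]
gives $d(c) \in B$, contradicting \eqref{eq notsmall}.
\end{proof}
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
The Moufang set is special by \cite{Seg09}. Suppose that $Q$ is not quadratic. By Theorems \ref{thm covering} and \ref{thm valuation}, an iterated ultrapower has a valuation pair. By Theorem \ref{thm quadratic}, $Q$ is quadratic on this ultrapower, and hence on $U$, a contradiction. So $Q$ is quadratic, and Proposition \ref{prop reduction} finishes the proof.
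\end{proof}

\end{document}
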